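\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Random potentials and a Weyl law for resonances]{\bf Random potentials and a Weyl law for scattering resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the closure of a bounded Lipschitz open set in $\RR^d$, with $d\geq 3$ odd. We prove that for almost every smooth real potential $V$ supported in $K$, the resonances of $-\Delta+V$ near the real axis obey a Weyl law. The constant is an integral, over all lines, of the diameter of the intersection of the line with $K$. It equals the classical Weyl constant exactly when $K$ is convex, and it gives an upper bound for every bounded real potential supported in $K$. In particular, the conjectured lower bound $cr^d$ for the number of resonances of modulus at most $r$ holds for almost every $V$. We also show that the distribution of all the resonances is almost surely determined by $K$, up to a relative error $r^{-1}\log r\log\log r$.
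\end{abstract}

\maketitle

\section{\bf Introduction.}\label{sec:intro}
The resonances of a bounded, compactly supported real potential $V$ on $\RR^d$, $d$ odd, are the poles $\lambda_j\in\CC$ of the meromorphic continuation of $(-\Delta+V-\lambda^2)^{-1}$ from the upper half-plane. Let $n_V(r)$ be the number of $\lambda_j$, with multiplicity, in $|\lambda|\leq r$. For $d=1$, Zworski \cite{Z1} proved that $n_V(r)\sim 2Lr/\pi$, where $L$ is the diameter of the support of $V$. For $d\geq 3$ one has $n_V(r)=O(r^d)$ \cite{Z3}. It is conjectured that $n_V(r)\geq cr^d$ for large $r$ when $V\neq 0$, and it is a long-standing problem to find asymptotic laws which replace the one-dimensional one (see \cite{Z4}).

We prove the lower bound, and such a law, for almost every potential with a prescribed support. Throughout, $d\geq 3$ is odd and $m:=d-1$. For a compact set $K\subset\RR^d$, a direction $\omega\in S^m$ and $y\in\omega^\perp$, let $L_K(y,\omega)$ be the diameter of $K\cap(y+\RR\omega)$, or $0$ if this set is empty. Put
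\begin{equation}\label{weylconst}
I(K):=\int_{S^m}\int_{\omega^\perp}L_K(y,\omega)\,dy\,d\omega,\qquad w(K):=\frac{I(K)}{d\,(2\pi)^d},
\end{equation}
and
$$n_V(r,\gamma):=\#\{j:\ 0<\Re\lambda_j\leq r,\ \Im\lambda_j\geq-\gamma\},\qquad \ell(r):=\log r\,\log\log r.$$
Suppose $K$ is the closure of a nonempty bounded open set with Lipschitz boundary. We show (Theorem \ref{weyl}) that almost every real $V\in C^\infty(\RR^d)$ supported in $K$ satisfies
\begin{equation}\label{law}
n_V(r,\gamma(r))\sim w(K)\,r^d\quad\hbox{whenever}\quad \frac{\gamma(r)}{\ell(r)}\to\infty\ \hbox{ and }\ \frac{\gamma(r)}{r}\to 0.
\end{equation}
The upper bound in (\ref{law}) holds for every $V$. ``Almost every'' is meant in the sense of prevalence: we add a fixed random series to an arbitrary potential, and (\ref{law}) then holds almost surely (a.s.). We also show that a.s. the distribution of all the resonances, not only those near $\RR$, is governed by a subharmonic function which depends only on $K$ (Theorem \ref{global}). If $K$ is a ball, this gives an asymptotic formula for $n_V(r)$ (Corollary \ref{ball}). We do not prove the conjecture for every $V$, nor that $n_V(r)/r^d$ converges when $K$ is not a ball.

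For every nonzero smooth real $V$ it is known that $\limsup n_V(r)/r>0$ \cite{SB}. Christiansen \cite{C1} brought plurisubharmonic functions into the subject, and Christiansen and Hislop \cite{CH} showed that generic potentials satisfy $\limsup\log n_V(r)/\log r=d$. Asymptotics of $n_V(r)$ were found for radial potentials with a jump at the boundary of a ball (\cite{Z2} and \cite{St}), and from these for generic bounded potentials in a ball (\cite{DV} and \cite{DN}; see also \cite{C2}). The result closest to (\ref{law}) is that of Sj\"ostrand \cite{S2}. He proves a semiclassical Weyl law near the real axis, with probability close to one, for $h$-dependent random perturbations of a class of potentials supported in a smooth strictly convex domain. In (\ref{law}) the potential is fixed and smooth on $\RR^d$, and $K$ need not be convex or connected. To our knowledge the constant (\ref{weylconst}) is new.

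The proof compares the logarithm of a random holomorphic function with a deterministic function, using an upper bound valid everywhere and a small ball estimate at each point. This technique is used for random polynomials in \cite{BL} and for determinants in \cite{S1}. The idea of lifting the small singular values of a complex symmetric operator by approximate point masses is due to Sj\"ostrand \cite{S1}. We combine it with the two-site argument of Aizenman and Molchanov \cite{AM}.

Sections \ref{sec:prob} and \ref{sec:scat} contain preliminaries on probability and on scattering. In section \ref{sec:det} we compare the scattering determinant of a random potential with a free determinant $f_K$. Section \ref{sec:axis} is deterministic and describes $f_K$ near the real axis. The results on resonances are deduced in section \ref{sec:res}, and section \ref{sec:op} lists some open problems.

\section{\bf Probabilistic preliminaries.}\label{sec:prob}
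We call $K$ {\it admissible} if it is the closure of a nonempty bounded open set with Lipschitz boundary. Fix $b\in C_0^\infty((0,1)^d)$ with $b\geq0$ and $\int b=1$. Let $\mathcal D_j$ be the set of dyadic cubes of side $2^{-j}$ contained in $K$. For $Q=x_Q+2^{-j}[0,1]^d$ put $b_Q(x):=b(2^j(x-x_Q))$. Given any real $V_0\in L^\infty(\RR^d)$ supported in $K$, we consider the {\it random potential}
\begin{equation}\label{model}
V:=V_0+\sum_{j=1}^\infty W_j,\qquad W_j:=\frac1{j!}\sum_{Q\in\mathcal D_j}\xi_Q\,b_Q,
\end{equation}
where the $\xi_Q$ are independent and uniformly distributed on $[-1,1]$.

\begin{remark}\label{prev}
The series $\sum W_j$ converges in $C^\infty(\RR^d)$, uniformly in $(\xi_Q)$. Its law is thus a compactly supported measure on the space of smooth real functions supported in $K$. A Borel set of potentials which has probability one for every $V_0$ is therefore {\it prevalent} in the sense of \cite{HSY}, both in this space and in $L^\infty(K;\RR)$. In particular it is dense.
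\end{remark}

The only probabilistic estimate we need is the following. Symmetry of $B$ plays the role that self-adjointness plays in \cite{AM}.

\begin{lemma}\label{wegner}
Let $B$ be a complex $N\times N$ matrix with $B^T=B$, and let $\xi_1,\dots,\xi_N$ be independent and uniform on $[-1,1]$. Then for $p>0$,
$$\Pr\bigl(\|(B+\diag(\xi_i))^{-1}\|>Np\bigr)\leq 5N^2/p.$$
\end{lemma}

\begin{proof}
All principal submatrices of $B+\diag(\xi_i)$ are a.s. invertible. Let $G$ be the inverse of the full matrix. It suffices to show that $\Pr(|G_{ik}|>p)\leq5/p$ for all $i,k$. Condition on the variables other than $\xi_i,\xi_k$ and take the Schur complement. If $i=k$, then $G_{ii}=(\xi_i-\alpha)^{-1}$ for a constant $\alpha\in\CC$, and the probability is at most $1/p$. If $i\neq k$, the Schur complement is symmetric, so
$$G_{ik}=\frac{-\beta}{(\xi_i-\alpha)(\xi_k-\alpha')-\beta^2}$$
for constants $\alpha,\alpha',\beta\in\CC$. Suppose $|G_{ik}|>p$. If $|\xi_k-\alpha'|\geq|\beta|/2$, then $\xi_i$ lies within $2/p$ of a point determined by $\xi_k$, which has probability at most $2/p$. The case $|\xi_i-\alpha|\geq|\beta|/2$ is the same. In the remaining case the denominator has modulus at least $3|\beta|^2/4$. Then $|\beta|<4/(3p)$, so $|\xi_i-\alpha|<1/p$, which has probability at most $1/p$.
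\end{proof}

\section{\bf Scattering preliminaries.}\label{sec:scat}
In this section $K\subset\{|x|\leq R\}$ is any compact set, and $V$ is real, supported in $K$, and bounded by $M$. Constants $C$ may depend on $d$, $K$ and $M$, and in Lemma \ref{potential} also on $V$.

We recall some facts from \cite{DZ}, sections 3.1, 3.2 and 3.7. The free resolvent is convolution with
\begin{equation}\label{green}
G_\lambda(x)=e^{i\lambda|x|}|x|^{2-d}P_d(\lambda|x|),
\end{equation}
where $P_d$ is a polynomial of degree $(d-3)/2$. We write $R_0(\lambda)$ for this operator on $L^2(K)$. It satisfies $\|R_0(\lambda)\|\leq C/|\lambda|$ for $\Im\lambda\geq-1$. Hence for $\Im\lambda\geq -1$ and $|\lambda|\geq r_0=r_0(K,M)$, the operator
$$T_V(\lambda):=V(I+R_0(\lambda)V)^{-1}$$
is holomorphic in $\lambda$ and has norm at most $2M$. It is symmetric for the bilinear form $(u,v):=\int_Kuv\,dx$. Define $H(\lambda):L^2(S^m)\to L^2(K)$ by
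$$H(\lambda)g(x):=\int_{S^m}e^{i\lambda x\cdot\omega}g(\omega)\,d\omega.$$
The scattering matrix is
$$S_V(\lambda)=I+\frac1{2i\lambda}\Bigl(\frac\lambda{2\pi}\Bigr)^mH(\bar\lambda)^*\,T_V(\lambda)\,H(\lambda).$$
It is unitary for real $\lambda$. Its determinant $D_V$ is meromorphic on $\CC$ and has finitely many poles in the upper half-plane. Up to finitely many exceptions, the zeros of $D_V$ in the upper half-plane are the points $\bar\lambda_j$, with the same multiplicities.

Let $Z(\lambda):=(\lambda/2\pi)^mH(\lambda)H(\bar\lambda)^*$. This is the operator on $L^2(K)$ with the symmetric kernel
$$\Bigl(\frac\lambda{2\pi}\Bigr)^m\int_{S^m}e^{i\lambda(x-x')\cdot\omega}\,d\omega,$$
and
\begin{equation}\label{detformula}
D_V(\lambda)=\det\Bigl(I+\frac1{2i\lambda}T_V(\lambda)Z(\lambda)\Bigr).
\end{equation}
Let $\sigma_1\geq\sigma_2\geq\cdots$ be the singular values of $Z(\lambda)$. We define the {\it free determinant}
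\begin{equation}\label{fk}
f_K(\lambda):=\frac12\log\det\bigl(I+Z(\lambda)^*Z(\lambda)\bigr)=\frac12\sum_k\log(1+\sigma_k^2).
\end{equation}
This is the logarithm of the Hilbert--Schmidt norm of the holomorphic family $\bigoplus_{k\geq 0}\bigwedge^kZ(\lambda)$, so it is continuous and subharmonic on $\CC$. Since $Z(\bar\lambda)=Z(\lambda)^*$, we have $f_K(\bar\lambda)=f_K(\lambda)$.

\begin{lemma}\label{sing}
Let $r=|\lambda|\geq1$. Then $\sigma_1\leq e^{Cr}$, at most $Cr^m$ of the $\sigma_k$ are $\geq e^{-r}$, and $\sum_k\min(\sigma_k,1)\leq Cr^m$. Consequently
\begin{equation}\label{fsize}
f_K(\lambda)=\sum_k\log^+\sigma_k+O(r^m)\leq Cr^d,
\end{equation}
and for $\Im\lambda\geq0$ and $r\geq r_0$,
\begin{equation}\label{upper}
\log|D_V(\lambda)|\leq f_K(\lambda)+Cr^m.
\end{equation}
\end{lemma}

\begin{proof}
The bound for $\sigma_1$ is clear. Replace $e^{i\lambda x\cdot\omega}$ in $H(\lambda)$ by its Taylor polynomial of degree $n$. For $n\geq Cr$ this changes $Z(\lambda)$ by at most $e^{-n}$ in norm. The new operator has rank at most $Cn^m$, a bound for the dimension of the polynomials of degree $n$ on $S^m$. Thus $\sigma_k\leq e^{-n}$ for $k>Cn^m$, which gives the other two bounds and (\ref{fsize}). We may assume $r_0\geq2M$. Then (\ref{detformula}) and Weyl's inequality give $|D_V(\lambda)|\leq\prod_k(1+\sigma_k)$, and (\ref{upper}) follows.
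\end{proof}

Set $U_V:=\log|D_V|$ for $\Im\lambda>0$ and $U_V:=0$ for $\Im\lambda\leq0$. Let
$$N_V(r):=\int_1^r\frac{n_V(t)}{t}\,dt.$$
The next lemma is a form of the usual counting argument (cf., \cite{St} and \cite{C2}).

\begin{lemma}\label{potential}
We have
\begin{equation}\label{riesz}
\Delta U_V=2\pi\sum_j\delta_{\bar\lambda_j}+\nu,\qquad |\nu|(\{|\lambda|\leq r\})\leq Cr^m\quad(r\geq 1).
\end{equation}
Moreover, for $r\geq1$,
\begin{equation}\label{ltwo}
\|U_V\|_{L^2(\{|\lambda|\leq r\})}\leq Cr^{d+1},\qquad n_V(r)\leq Cr^d,
\end{equation}
\begin{equation}\label{jensen}
N_V(r)=\frac1{2\pi}\int_0^\pi U_V(re^{i\theta})\,d\theta+O(r^m).
\end{equation}
\end{lemma}

\begin{proof}
For large real $\lambda$, the operators $H$ and $\partial_\lambda H$ have bounded Hilbert--Schmidt norms, and $T_V$ and $\partial_\lambda T_V$ are bounded. Hence on $\RR$,
$$|D_V'/D_V|=|\tr(S_V^{-1}S_V')|\leq C(1+|\lambda|^{d-2}).$$
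Since $|D_V|=1$ on $\RR$, the function $U_V$ is continuous across $\RR$, and the jump of its normal derivative obeys the same bound. This proves (\ref{riesz}), the finitely many exceptional points being included in $\nu$. Let $q$ be the monic polynomial whose zeros are the poles of $D_V$ in the upper half-plane. For large $C$,
$$u:=U_V+\log|q|+C|\Im\lambda|\,(1+|\lambda|^{d-2})$$
is subharmonic on $\CC$, and $u\leq C'(1+|\lambda|)^d$ by Lemma \ref{sing}. The subharmonic functions $r^{-d}u(r\,\cdot)$, $r\geq1$, are locally uniformly bounded above, and their suprema on the unit disk are bounded below. They are therefore bounded in $L^2_{loc}$ and have locally bounded Riesz masses. This gives (\ref{ltwo}). Finally (\ref{jensen}) is Jensen's formula applied to (\ref{riesz}).
\end{proof}

\section{\bf Determinant asymptotics: random potentials.}\label{sec:det}
In this section $K$ is admissible and $V$ is given by (\ref{model}). We take $M:=\|V_0\|_\infty+2\|b\|_\infty$, which bounds $V$ for all values of the $\xi_Q$. We show that (\ref{upper}) is a.s. close to an equality.

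\begin{theorem}\label{main}
Almost surely there is $g\in L^1(\CC)$ such that, for all large $r$,
$$|U_V(\lambda)-f_K(\lambda)|\leq Cr^m\ell(r)+g(\lambda)\qquad(\Im\lambda>0,\ |\lambda|\leq r).$$
\end{theorem}

The theorem will follow from a small ball estimate at a single point.

\begin{proposition}\label{smallball}
For each $A>0$ there is $C_A$ such that for $\Im\lambda\geq0$ and $r=|\lambda|\geq C_A$,
$$\Pr\bigl(\log|D_V(\lambda)|<f_K(\lambda)-C_Ar^m\ell(r)\bigr)\leq r^{-A}.$$
\end{proposition}

Fix such a $\lambda$, with $r$ large. Since $Z(\lambda)$ is compact and has a symmetric kernel, it has a Takagi decomposition
$$Z(\lambda)=\sum_k\sigma_k\,(\,\cdot\,,u_k)\,u_k$$
with $u_k$ orthonormal in $L^2(K)$. Since $K$ is admissible, each $x\in K$ is the vertex of a truncated convex cone $\mathcal C_x\subset K$ congruent to a fixed one. We first prove a Bernstein--Markov inequality.

\begin{lemma}\label{markov}
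Let $u$ be a linear combination of the $u_k$ with $\sigma_k\geq e^{-r}$. Let $|V'|\leq M$, and put $\tilde u:=(I+R_0(\lambda)V')^{-1}u$. Then $\tilde u$ is the restriction of a $C^1$ function on $\RR^d$, and
$$\tfrac12\|u\|_{L^2(K)}\leq\|\tilde u\|_{L^2(K)},\qquad \sup_K\,(|\tilde u|+|\nabla\tilde u|)\leq r^C\|u\|_{L^2(K)}.$$
\end{lemma}

\begin{proof}
Assume $\|u\|_{L^2(K)}=1$. Since $\|R_0V'\|\leq1/2$, we have $1/2\leq\|\tilde u\|_{L^2(K)}\leq2$. We can write $u=Z(\lambda)v$ with $\|v\|\leq e^r$. Expanding $e^{i\lambda x\cdot\omega}$ in powers of $x$, we find a polynomial $P$ of degree $n\leq Cr$ with $|u-P|+|\nabla(u-P)|\leq1$ on $K$. Markov's inequality for convex bodies \cite{W} gives $\sup_{\mathcal C_x}|\nabla P|\leq Cn^2\sup_{\mathcal C_x}|P|$. Hence $|P|$ exceeds half of its maximum over $\mathcal C_x$ on a subset of $\mathcal C_x$ of volume at least $cn^{-2d}$. As $\|P\|_{L^2(K)}\leq C$, we get $|u|+|\nabla u|\leq r^C$ on $K$.

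Now $\tilde u=u-R_0V'\tilde u$, and by (\ref{green}),
$$|G_\lambda(x)|+|\nabla G_\lambda(x)|\leq Cr^d|x|^{1-d}\qquad(|x|\leq2R).$$
By Young's inequality, $R_0$ maps $L^p(K)$ to $L^{p'}(K)$ with norm at most $Cr^d$ when $1/p-1/p'=1/(2d)$. Using the equation $d$ times, starting from $p=2$, we obtain $\|\tilde u\|_\infty\leq r^C$. One more use gives the assertions on $\nabla\tilde u$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smallball}]
We use only one level $j$ of (\ref{model}). Put
$$\delta:=2^{-j},\qquad\kappa:=\delta^d/j!,\qquad\tau:=\kappa\delta.$$
The integer $j$ will be chosen below, comparable to $\log r$. Thus $\log(1/\tau)=O(\ell(r))$, and $\tau\geq e^{-r}$ for large $r$. Until $j$ is chosen, constants do not depend on it.

{\it Step 1: reduction to a finite matrix.} Let $N$ be the number of $\sigma_k\geq\tau$. By Lemma \ref{sing}, $N\leq Cr^m$. Let $t$ be the symmetric matrix with entries $(2i\lambda)^{-1}(T_Vu_k,u_l)$, so that $\|t\|\leq1/2$, and let $\sigma:=\diag(\sigma_k)$. By (\ref{detformula}),
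$$D_V(\lambda)=\det(I+\sigma^{1/2}t\sigma^{1/2}).$$
Split the indices into $k\leq N$ and $k>N$. The second diagonal block is $I+X$, where $\|X\|\leq1/2$ and $X$ has trace norm at most $Cr^m$. Its determinant therefore has modulus at least $e^{-Cr^m}$. Taking the Schur complement,
$$|D_V(\lambda)|\geq e^{-Cr^m}\,|\det F|\prod_{k\leq N}\sigma_k,\qquad F:=(\sigma^{-1}+t)_{k,l\leq N}+O(\tau).$$
Here and below, errors are measured in operator norm. With (\ref{fsize}) this gives
\begin{equation}\label{reduce}
\log|D_V(\lambda)|\geq f_K(\lambda)+\log|\det F|-Cr^m\log(1/\tau).
\end{equation}
If $N=0$ we are done, so assume $N\geq1$.

{\it Step 2: linearization.} Condition on the $\xi_Q$ at all levels other than $j$. This fixes $V':=V-W_j$. Put $\tilde u_k:=(I+R_0V')^{-1}u_k$. The resolvent identity gives
$$T_V=T_{V'}+(I+V'R_0)^{-1}W_j(I+R_0V')^{-1}+O(\|W_j\|_\infty^2).$$
For large $j$ we have $\|W_j\|_\infty^2\leq C/(j!)^2\leq\kappa\delta$. Since $(I+V'R_0)^{-1}$ is the transpose of $(I+R_0V')^{-1}$, it follows that
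\begin{equation}\label{linear}
2i\lambda F=F_0+\Bigl(\int_KW_j\,\tilde u_k\tilde u_l\,dx\Bigr)_{k,l\leq N}+O(r\kappa\delta),
\end{equation}
where $F_0$ is symmetric and does not depend on $W_j$.

{\it Step 3: Fekete points.} Choose $x_1,\dots,x_N\in K$ maximizing $|\det\Phi|$, where $\Phi:=(\tilde u_k(x_i))_{i,k\leq N}$. The associated Lagrange functions in the span of $\tilde u_1,\dots,\tilde u_N$ are bounded by $1$ on $K$. By Lemma \ref{markov}, $\|\Phi^{-1}\|\leq C\sqrt N$, and the Lagrange functions have gradient at most $r^C$ on $K$.

For each $i$ choose $Q_i\in\mathcal D_j$ contained in $\mathcal C_{x_i}$ and within distance $C\delta$ of $x_i$. The segments from $x_i$ to $Q_i$ lie in $K$. If $r^C\delta$ is small, the $i$-th Lagrange function is close to $1$ on $Q_i$ and close to $0$ on $Q_k$ for $k\neq i$. The cubes $Q_i$ are then distinct.

Condition also on the $\xi_Q$, $Q\in\mathcal D_j$, other than $\xi_i:=\xi_{Q_i}$. By Lemma \ref{markov},
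$$\frac1{j!}\int b_{Q_i}\tilde u_k\tilde u_l\,dx=\kappa\,\tilde u_k(x_i)\tilde u_l(x_i)+O(r^C\kappa\delta).$$
Thus (\ref{linear}) becomes
$$2i\lambda F=\kappa\,\Phi^T\bigl(B+\diag(\xi_i)+E\bigr)\Phi,\qquad\|E\|\leq r^{C_1}\delta,$$
where $B$ is symmetric and does not depend on $\xi_1,\dots,\xi_N$. We take $C_1$ larger than the earlier exponents $C$.

{\it Step 4: conclusion.} Let $j$ be the least integer with $\delta\leq\frac12r^{-C_1-A-3d}$. Apply Lemma \ref{wegner} with $p=r^{A+2d}$. For large $r$, with conditional probability at least $1-r^{-A}$,
$$\|(B+\diag(\xi_i))^{-1}\|\leq r^{A+3d}.$$
On this event the least singular value of $B+\diag(\xi_i)+E$ is at least $\frac12r^{-A-3d}$. That of $F$ is then at least $e^{-O(\ell(r))}$, so $\log|\det F|\geq-O(r^m\ell(r))$. All the bounds are uniform in the conditioned variables, and the result follows from (\ref{reduce}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
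Take $A=2d+6$. Let $\mathcal B$ be the set of $\lambda$ with $\Im\lambda>0$ and $|\lambda|\geq C_A$ at which the event in Proposition \ref{smallball} occurs. By Fubini's theorem, $\int_{\mathcal B}|\lambda|^{2d+3}$ has finite expectation, so it is a.s. finite. By (\ref{fsize}) and (\ref{ltwo}),
$$\int_{|\lambda|\geq1}|U_V-f_K|^2\,|\lambda|^{-2d-3}<\infty.$$
By the Cauchy--Schwarz inequality, $|U_V-f_K|$ is a.s. integrable on $\mathcal B$. Let $g$ be its restriction to the union of $\mathcal B$ and a large fixed disk. At the remaining points the estimate follows from (\ref{upper}) and the definition of $\mathcal B$.
\end{proof}

\section{\bf The free determinant near the real axis.}\label{sec:axis}
We now show that $f_K(r+is)$ behaves like $s\,(r/2\pi)^mI(K)$ for $1\ll s\ll r$. We prove an upper bound when $s$ is a small multiple of $r$, and a lower bound when $s$ is a large constant. Subharmonicity will account for the range in between.

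\begin{proposition}\label{axisupper}
Let $K$ be compact. For each $\epsilon>0$ there is $\theta_0>0$ such that for $0<\theta\leq\theta_0$,
$$\limsup_{r\to\infty}\,r^{-d}f_K(r+i\theta r)\leq\theta\,(2\pi)^{-m}\bigl(I(K)+\epsilon\bigr).$$
\end{proposition}

\begin{proof}
We write $Z(\lambda)$, up to a small error, as a sum of rank one operators indexed by lines. In this proof $C$ depends only on $d$ and $R$.

For $0<\eta<1$, let $L^\eta(y,\omega)$ be the maximum of $(x'-x)\cdot\omega$ over the $x,x'\in K$ within distance $\eta$ of $y+\RR\omega$, or $0$ if there are no such points. Put $I^\eta(\omega):=\int_{\omega^\perp}L^\eta\,dy$. As $\eta\downarrow0$ we have $L^\eta\downarrow L_K$ by compactness, so $\int I^\eta\,d\omega\to I(K)$. Fix $\eta$, and let $\rho>0$ be small compared with $\eta$. Applying a rotation, we see that
\begin{equation}\label{rotate}
I^{2\eta}(\omega')\leq I^{3\eta}(\omega)+C\rho\quad\hbox{if}\quad|\omega-\omega'|\leq d\rho.
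\end{equation}

By a {\it patch} we mean the image $\Omega_a$ of an open cube $Q_a\subset\omega_a^\perp$, with center $0$ and side $\rho_a\leq\rho$, under the chart
$$\omega(z)=z+\sqrt{1-z\cdot z}\ \omega_a,\qquad \omega_a\in S^m.$$
By Vitali's covering theorem and compactness, finitely many patches cover $S^m$ with $\sum_a|\Omega_a|\leq|S^m|+\rho$. Since $|Q_a|\leq|\Omega_a|$, (\ref{rotate}) gives
\begin{equation}\label{cover}
\sum_a|Q_a|\,I^{2\eta}(\omega_a)\leq\int_{S^m}I^{3\eta}\,d\omega+C\rho.
\end{equation}

Let $C_*$ denote constants which may depend on $\eta$ and the cover. For each $n\geq 1$ there are $\chi_a,\chi_a'\in C_0^\infty(\Omega_a)$ with $\sum_a\chi_a\chi_a'=1$ whose derivatives of order $l\leq n$ in the charts are bounded by $C_*(C_*n)^l$. These are obtained from the cutoffs of \cite{H}, Theorem 1.4.2, since such bounds are preserved by products and by analytic changes of variables. We absorb the Jacobian of the chart into $\chi_a$. Take $n=\lfloor cr\rfloor$, with $c>0$ so small that $C_*c\leq\rho$ and $c\leq\rho^2$.

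Let $\lambda=r+is$ with $s=\theta r$. By Parseval's formula on the cubes $Q_a$, the kernel of $Z(\lambda)$ is
\begin{equation}\label{parseval}
\Bigl(\frac\lambda{2\pi}\Bigr)^m\sum_a\frac1{|Q_a|}\sum_{y\in Y_a}\alpha_{a,y}(x)\,\alpha'_{a,y}(x'),
\end{equation}
where $Y_a\subset\omega_a^\perp$ is the lattice $\frac{2\pi}{r\rho_a}\ZZ^m$ and
$$\alpha_{a,y}(x):=\int\chi_a\,e^{i\lambda x\cdot\omega(z)-iry\cdot z}\,dz,\qquad
\alpha'_{a,y}(x):=\int\chi'_a\,e^{-i\lambda x\cdot\omega(z)+iry\cdot z}\,dz.$$
For $x\in K$ write $e^{i\lambda x\cdot\omega(z)}=e^{i\lambda x\cdot\omega_a}e^{irx\cdot z}h_x(z)$, with
$$h_x(z):=\exp\Bigl(-s\,x\cdot z+i\lambda\,(x\cdot\omega_a)\bigl(\sqrt{1-z\cdot z}-1\bigr)\Bigr).$$
For complex $z$ within $\rho$ of $Q_a$ we have $\log|h_x(z)|\leq C\rho s+C\rho r|\Im z|$. Cauchy's estimate on disks of radius $n/(\rho r)\leq\rho$ gives
$$|\partial_{z_k}^lh_x|\leq(\rho r)^l\,e^{C\rho s+Cn}\quad\hbox{on }Q_a,\quad l\leq n.$$
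Let $\pi_a$ be the orthogonal projection onto $\omega_a^\perp$. Integrating by parts $n$ times in the coordinate where $y-\pi_ax$ is largest, or not at all, we obtain
\begin{equation}\label{packet}
|\alpha_{a,y}(x)|\leq C_*\,e^{-s\,x\cdot\omega_a+C\rho s}\min\Bigl(1,\frac{C\rho}{|y-\pi_ax|}\Bigr)^n.
\end{equation}
The same bound holds for $\alpha'_{a,y}$ with $+s\,x\cdot\omega_a$ in the exponent. As $C$ does not depend on the cover, we may assume that $\rho$ was chosen with $C\rho\leq\eta/2$.

In (\ref{parseval}), replace $\alpha_{a,y}(x)$ and $\alpha'_{a,y}(x)$ by $0$ where $|y-\pi_ax|>\eta$. By (\ref{packet}) this changes $Z(\lambda)$ by at most $C_*r^{2m}2^{-n}e^{Cs}$ in norm. This tends to $0$ if $\theta\leq\theta_0$, with $\theta_0$ a small multiple of $c$. For large $r$, what remains is a sum of at most $Cr^m$ rank one operators, and the one with index $(a,y)$ has norm at most
$$C_*r^m\exp\bigl(sL^\eta(y,\omega_a)+C\rho s\bigr).$$
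If $b_1\geq b_2\geq\cdots$ are these norms, followed by zeros, then $\sigma_k\leq Cr^mb_k+1$. Only $O(r^m)$ of the $\sigma_k$ exceed $1$, so (\ref{fsize}) yields
$$f_K(\lambda)\leq s\sum_a\sum_{y\in Y_a}L^\eta(y,\omega_a)+C\rho\,sr^m+C_*r^m\log r.$$
For large $r$ the inner sum is at most $(r/2\pi)^m|Q_a|\,I^{2\eta}(\omega_a)$. The result now follows from (\ref{cover}), on taking first $\eta$ and then $\rho$ small.
\end{proof}

\begin{proposition}\label{axislower}
Let $K$ be admissible, let $\beta\in C_0^\infty((0,\infty))$ be nonnegative, and let $\gamma(r)\to\infty$. Then
$$\liminf_{r\to\infty}\,r^{-d}\int_{|\Im\lambda|\leq\gamma(r)}\beta\Bigl(\frac{\Re\lambda}r\Bigr)\,\Delta f_K\ \geq\ \frac{2I(K)}{(2\pi)^m}\int_0^\infty\beta(t)\,t^m\,dt.$$
\end{proposition}

\begin{proof}
Fix $s>0$. For $|\Im\lambda|\leq s$ and $t=\Re\lambda\geq1$, stationary phase bounds the kernel of $Z(\lambda)$ by $C_st^m(1+t|x-x'|)^{-m/2}$. Hence
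\begin{equation}\label{hs}
0\leq f_K(\lambda)\leq\tfrac12\|Z(\lambda)\|_{HS}^2\leq C_st^m.
\end{equation}
In particular $f_K(t)\leq Ct^m$, with $C$ independent of $s$.

Next we bound $f_K$ from below at $\lambda=t+is$. Let $\chi$ be smooth, with $0\leq\chi\leq1$ and with support in the interior of $K$. The singular values of $Z_\chi:=\chi Z(\lambda)\chi$ are at most those of $Z(\lambda)$. The nonzero eigenvalues of $Z_\chi^*Z_\chi$ are those of $\Gamma_+\Gamma_-$, where
$$\Gamma_+:=\Bigl|\frac\lambda{2\pi}\Bigr|^mH(\lambda)^*\chi^2H(\lambda),\qquad
\Gamma_-:=\Bigl|\frac\lambda{2\pi}\Bigr|^mH(\bar\lambda)^*\chi^2H(\bar\lambda).$$
These operators on $L^2(S^m)$ have kernels
$$\Bigl|\frac\lambda{2\pi}\Bigr|^m\int\chi(x)^2\,e^{-itx\cdot(\omega-\omega')\mp s\,x\cdot(\omega+\omega')}\,dx,$$
which are $O(t^{-\infty})$ away from the diagonal. Near the diagonal, integrate first in the direction $\omega+\omega'$, which is orthogonal to $\omega-\omega'$. This exhibits $\Gamma_\pm$ as semiclassical pseudodifferential operators with parameter $1/t$ and compactly supported symbols (cf., \cite{BP} for $s=0$). The principal symbols at the covector $-y\in\omega^\perp$ are
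$$g_\pm(y,\omega)=\int_\RR\chi(y+v\omega)^2\,e^{\mp2sv}\,dv.$$
Thus the $\Gamma_\pm$ are uniformly bounded, and for each $k\geq1$,
$$\lim_{t\to\infty}\,(2\pi/t)^m\tr(\Gamma_+\Gamma_-)^k=\iint(g_+g_-)^k\,dy\,d\omega.$$
Approximating $v^{-1}\log(1+v)$ uniformly by polynomials, we conclude that
\begin{equation}\label{szego}
\liminf_{t\to\infty}\,(2\pi/t)^mf_K(t+is)\geq J(s,\chi):=\frac12\iint\log(1+g_+g_-)\,dy\,d\omega.
\end{equation}

Since $\Delta f_K\geq0$ and $\gamma(r)\geq s$ for large $r$, the integral in the statement is at least
$$\int\beta\Bigl(\frac{\Re\lambda}r\Bigr)\Bigl(1-\frac{|\Im\lambda|}s\Bigr)_+\Delta f_K.$$
By Green's formula, the symmetry of $f_K$ and (\ref{hs}), this equals
$$\frac2s\int\beta(t/r)\bigl(f_K(t+is)-f_K(t)\bigr)\,dt+O_s(r^{m-1}).$$
By (\ref{szego}), the lower limit in the statement is therefore at least
$$\frac2{(2\pi)^m}\cdot\frac{J(s,\chi)-C}s\int_0^\infty\beta(t)\,t^m\,dt.$$
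As $s\to\infty$, the function $(2s)^{-1}\log(1+g_+g_-)$ tends to the diameter of $\{\chi>0\}\cap(y+\RR\omega)$. Apply Fatou's lemma, and then let $\{\chi>0\}$ exhaust the interior of $K$. This proves the proposition with $K$ replaced by its interior in (\ref{weylconst}).

It remains to see that this replacement does not change $I(K)$. Fix $\omega$. By Rademacher's theorem and the area formula, the points of $\partial K$ with no tangent plane, or with a tangent plane parallel to $\omega$, project to a null set in $\omega^\perp$. For $y$ outside this set, the line $y+\RR\omega$ crosses $\partial K$ transversally wherever it meets it. Each point of $K$ on this line is then a limit of interior points on the line, and the two diameters agree.
\end{proof}

\section{\bf Resonance asymptotics.}\label{sec:res}
We can now prove the Weyl law.

\begin{theorem}\label{weyl}
Let $d\geq3$ be odd.
\begin{enumerate}
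\item[(a)] If $K\subset\RR^d$ is compact, $V\in L^\infty$ is real and supported in $K$, and $0\leq\gamma(r)=o(r)$, then
$$\limsup_{r\to\infty}\,r^{-d}\,n_V(r,\gamma(r))\leq w(K).$$
\item[(b)] Let $K$ be admissible and let $V$ be given by (\ref{model}), with $V_0$ arbitrary. Then almost surely
$$\lim_{r\to\infty}r^{-d}\,n_V(r,\gamma(r))=w(K)$$
for all functions $\gamma$ with $\gamma(r)/\ell(r)\to\infty$ and $\gamma(r)=o(r)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Fix $0<\epsilon<1$. Choose $\beta\in C_0^\infty((\epsilon/2,1+\epsilon))$ with $0\leq\beta\leq1$ and $\beta=1$ on $[\epsilon,1]$. For small $\theta>0$, apply (\ref{riesz}) to
$$\psi(\lambda):=\beta\Bigl(\frac{\Re\lambda}r\Bigr)\Bigl(1-\frac{|\Im\lambda|}{\theta r}\Bigr)_+.$$
Since $U_V=0$ for $\Im\lambda\leq0$, Green's formula gives
$$2\pi\sum_j\psi(\bar\lambda_j)\leq\frac1\theta\int\beta(t)\,U_V\bigl(r(t+i\theta)\bigr)\,dt+\frac{C_\epsilon}{r^2}\int_{\operatorname{supp}\psi}|U_V|+Cr^m.$$
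The support of $\psi$ has area $O(\theta r^2)$, so by (\ref{ltwo}) the middle term is at most $C_\epsilon\sqrt\theta\,r^d$. In the first term we use (\ref{upper}), and then Proposition \ref{axisupper} with $rt$ and $\theta/t$ in place of $r$ and $\theta$. The upper limit may be taken under the integral sign by (\ref{fsize}). For $\theta\leq\epsilon\theta_0/2$ we get
$$\limsup_{r\to\infty}\,r^{-d}\sum_j\psi(\bar\lambda_j)\leq\frac{I(K)+\epsilon}{(2\pi)^d}\cdot\frac{(1+\epsilon)^d}d+C_\epsilon\sqrt\theta.$$
Among the resonances counted by $n_V(r,\gamma(r))$, those with $\Re\lambda_j\geq\epsilon r$ have $\psi(\bar\lambda_j)=1-o(1)$. For large $r$ the others number at most $n_V(2\epsilon r)\leq C(\epsilon r)^d$. Now let $\theta\to0$ and then $\epsilon\to0$.

(b) Suppose that the conclusion of Theorem \ref{main} holds. Choose $\beta\in C_0^\infty((0,1))$ and an even $\zeta\in C_0^\infty((-1,1))$, both with values in $[0,1]$, such that $\zeta=1$ on $[-1/2,1/2]$. Write $\gamma=\gamma(r)$ and put
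$$\psi(\lambda):=\beta(\Re\lambda/r)\,\zeta(\Im\lambda/\gamma).$$
For large $r$ we have $\int|\Delta\psi|\leq Cr/\gamma$ and $|\Delta\psi|\leq C$. By (\ref{riesz}) and Theorem \ref{main},
$$2\pi\sum_j\psi(\bar\lambda_j)=\int_{\Im\lambda>0}f_K\,\Delta\psi+O\bigl(r^d\ell(r)/\gamma\bigr)+O(r^m).$$
The errors are $o(r^d)$. Both $f_K$ and $\psi$ are invariant under conjugation, so the integral equals $\frac12\int_\CC\psi\,\Delta f_K$. Proposition \ref{axislower}, applied with $\gamma/2$, now gives
$$\liminf_{r\to\infty}\,r^{-d}\,n_V(r,\gamma)\geq\frac{I(K)}{(2\pi)^d}\int_0^1\beta(t)\,t^m\,dt.$$
As $\beta$ increases to $1$ on $(0,1)$, the right side tends to $w(K)$. Together with (a) this proves (b).
\end{proof}

The resonances of a real potential are symmetric about the imaginary axis. Using Remark \ref{prev}, we obtain the conjectured lower bound for almost every potential.

\begin{corollary}\label{lower}
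Let $K$ be admissible. For a prevalent set of real $V\in C^\infty(\RR^d)$ supported in $K$,
$$\liminf_{r\to\infty}\,r^{-d}\,n_V(r)\geq2w(K)>0.$$
\end{corollary}

\begin{remark}
Let $B_1$ be the unit ball of $\RR^d$. By Fubini's theorem,
$$\frac{|B_1|\,|K|}{(2\pi)^d}\leq w(K)\leq\frac{|B_1|\,|\operatorname{conv}K|}{(2\pi)^d}.$$
The left side is the Weyl constant of the Dirichlet Laplacian on $K$. For admissible $K$, the first inequality is an equality exactly when $K$ is convex, since otherwise an open set of lines leaves $K$ and enters it again. For $d=1$, formula (\ref{weylconst}) gives $2w(K)=2L/\pi$, the constant of \cite{Z1}.
\end{remark}

\begin{remark}
The lower restriction on $\gamma$ is optimal up to the factor $\log\log r$. Indeed, for each $A$, a smooth compactly supported potential has only finitely many resonances with $\Im\lambda\geq-A\log|\lambda|$ (\cite{DZ}, section 4.6). Hence $n_V(r,A\log r)=o(r^d)$.
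\end{remark}

We turn to the resonances far from the real axis. Put
$$\mathcal N_K(r):=\frac1{2\pi}\int_0^\pi f_K(re^{i\theta})\,d\theta.$$

\begin{theorem}\label{global}
Let $K$ be admissible. Every real $V\in L^\infty$ supported in $K$ satisfies $N_V(r)\leq\mathcal N_K(r)+O(r^{d-1})$. If $V$ is given by (\ref{model}), then almost surely
$$N_V(r)=\mathcal N_K(r)+O\bigl(r^{d-1}\ell(r)\bigr),$$
and for every $\psi\in C_0^\infty(\CC)$,
$$\sum_j\psi(\bar\lambda_j/r)=\frac1{2\pi}\int_{\Im\lambda>0}f_K(r\lambda)\,\Delta\psi(\lambda)+O\bigl(r^{d-1}\ell(r)\bigr).$$
Moreover $cr^d\leq\mathcal N_K(r)\leq Cr^d$ for large $r$, with $c>0$.
\end{theorem}

\begin{proof}
The first assertion follows from (\ref{jensen}) and (\ref{upper}). For the reverse inequality, average (\ref{jensen}) over the radii in $[r-1,r]$ and apply Theorem \ref{main}. Since $N_V$ and $\mathcal N_K$ are increasing, we get
$$N_V(r)\geq\mathcal N_K(r-1)-O(r^m\ell(r)).$$
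Now $2\mathcal N_K$ is the circular mean of the subharmonic function $f_K$, so it is convex in $\log r$. It is $O(r^d)$ by (\ref{fsize}), and hence $\mathcal N_K(r)-\mathcal N_K(r-1)=O(r^m)$. The formula involving $\psi$ is immediate from (\ref{riesz}) and Theorem \ref{main}. The lower bound for $\mathcal N_K$ follows from the first assertion and Corollary \ref{lower}.
\end{proof}

Let $K$ be a ball of radius $a$. By \cite{Z2} and \cite{St}, there is an explicit constant $c_d>0$ such that
$$N_V(r)\leq\frac{c_d}d\,a^dr^d+o(r^d)$$
for every bounded real $V$ supported in $K$, with equality when $V$ is the indicator function of $K$.

\begin{corollary}\label{ball}
For a prevalent set of real $V\in C^\infty(\RR^d)$ supported in a ball of radius $a$, we have $n_V(r)\sim c_d\,a^dr^d$.
\end{corollary}

\begin{proof}
Theorem \ref{global} applied to the indicator function bounds $\mathcal N_K$ from below, and applied to a random potential it bounds $\mathcal N_K$ from above. This gives $\mathcal N_K(r)\sim c_da^dr^d/d$. Hence a.s. $N_V(r)\sim c_da^dr^d/d$. Since $n_V$ is increasing, this asymptotic relation may be differentiated.
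\end{proof}

\section{\bf Open problems.}\label{sec:op}
\begin{enumerate}
\item Does $r^{-d}f_K(r\lambda)$ converge as $r\to\infty$ for every admissible $K$? By Theorem \ref{global}, a positive answer to this deterministic question would give $n_V(r)\sim c(K)r^d$ for almost every $V$ supported in $K$.
\item Does (\ref{law}) hold for $tV$, for almost every real $t$, when $V$ is a fixed smooth function which is positive in the interior of $K$ and zero elsewhere?
\item Is there an analogue of Theorem \ref{weyl} for random compactly supported perturbations of the Euclidean metric?
\end{enumerate}

\end{document}
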